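\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\lng}{\langle}
\newcommand{\rng}{\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\begin{document}
\title[Modular multiplicities for spherical subgroups]
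{Modular multiplicities and cohomology for spherical subgroups of
finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the boundary of Deligne--Lusztig varieties, we show that the cohomology
of a spherical subgroup of a finite reductive group, with coefficients in a
simple module of the whole group, has only finitely many possible Poincar\'e
series as the finite field, the non-defining characteristic and the module vary.
This gives uniform bounds for the modular multiplicities of finite symmetric
spaces and for all Ext groups between simple modules. We deduce that the cohomology of a
simple module for an arbitrary finite group is bounded in terms of the degree,
the characteristic and the sectional rank.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected reductive group over a finite field $\Fq$ of
characteristic $p$, with Frobenius map $F$. Let $H$ be an $F$-stable
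\textbf{spherical} subgroup, that is, one with finitely many orbits on the flag
variety. Let $\ell$ be a prime \textbf{different from} $p$, and put
$\Lambda=\overline{\mathbb{F}}_\ell$. This paper concerns the way in which a
simple $\Lambda G^F$-module $L$ enters into the permutation module on $G^F/H^F$,
as measured by the numbers
\begin{equation}\label{multeqn}
\dim\Ext^i_{G^F}(\Ind_{H^F}^{G^F}(1),L)=\dim H^i(H^F,L),\qquad i\geq 0.
\end{equation}
For $i=0$ this is the multiplicity $\dim L^{H^F}$. In general it counts the
copies of the projective cover of $L$ in the $i$th term of the minimal
projective resolution of $\Ind_{H^F}^{G^F}(1)$. We will prove that, for a given
type of pair $(G,H)$, only finitely many sequences \eqref{multeqn} occur as
$p$, $q$, $\ell$ and $L$ vary.

When $\ell\nmid|G^F|$, only $i=0$ matters and we are in ordinary character
theory. For symmetric subgroups, Lusztig \cite{symmfinite} computed the inner
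product of the permutation character with any Deligne--Lusztig character.
Henderson used this to find all the multiplicities for $GL_n$ \cite{hendgl}, and
for $PGSp_n$ and $PGO_n^\pm$ in $PGL_n$ \cite{hendpgl}. His formulas show that
the multiplicities do not grow with $q$. The same boundedness was proved for
general spherical spaces by Aizenbud and Avni \cite{aizavni} in type $A$, and by
Shechter \cite{shechter} in all types.

One cannot pass to the modular case simply by reducing these decompositions
modulo $\ell$, because composition multiplicities are \textbf{not} bounded.
\begin{example}
Let $q$ be odd. By \cite[\S2]{hendpgl},
$\Ind_{PGO_2^+(\Fq)}^{PGL_2(\Fq)}(1)$ contains the cuspidal character attached
to $\{\xi,\xi^{-1}\}$ whenever $\xi$ is a non-square character of the cyclic
group of order $q+1$ with $\xi^2\neq1$. If $\ell$ is odd and $\ell^a\mid q+1$,
at least $(\ell^a-1)/2$ of these characters have the same reduction modulo $\ell$.
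\end{example}

Two special cases of our problem have their own history. For $H=G$ it is the
problem of bounding $H^i(G^F,L)$ in terms of $i$ and the rank, which Guralnick
and Tiep \cite{gtfirst} solved for $i=1$. For the diagonal subgroup of
$G\times G$ it is the corresponding problem for $\Ext^i_{G^F}(L,L')$. We know of
no earlier solution of either problem in all degrees. Guralnick and Tiep
\cite{gtsect} went on to ask for a bound valid for \textbf{all} finite groups,
in terms of $\ell$, $i$ and the sectional $\ell$-rank; they obtained one for
$i=1$ and gave a reduction theorem for higher degrees. We will prove such a bound
for every $i$. Since the Sylow $\ell$-subgroups in these questions can be
arbitrarily large, finiteness statements for a fixed defect group, such as
Donovan's conjecture, do not answer them.

Our approach has two main steps. First, we estimate the multiplicities with $L$
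replaced by the cohomology complex of a Deligne--Lusztig variety. As in
\cite{symmfinite}, we cut the variety into pieces according to the $H$-orbits on
the flag variety; the Frobenius map then disappears from the equations, and
Katz's method \cite{katz} bounds the Betti numbers. Second, we show that the
cohomology of this complex has bounded length, which allows us to pass to simple
modules by dimension shifting. The key is an inequality (Lemma
\ref{boundarylemma}): the part of the cohomology lying outside the middle degree
is at most a constant multiple of the cohomology of smaller Deligne--Lusztig
varieties. This is a quantitative form of an argument of Bonnaf\'e and Rouquier
\cite{brderived}, which Dudas \cite{dudas} applied to decomposition numbers.

The second step also bounds the decomposition numbers of $G^F$ (Theorem
\ref{decompthm}). We claim less novelty for this: Eteve \cite{eteve} has used
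tilting sheaves to construct projective generators with explicit characters, and
a bound for decomposition numbers can be extracted from such a construction.
Proposition \ref{lengthprop} below plays the role of those generators, but we
do not use his results. Our constants are not made explicit, and we do not
obtain formulas for the individual multiplicities.

The general statement needs some notation, so here is what it says for the groups of
\cite{hendpgl}. For each even $n$ there is a constant $C_n$ such that, if $q$ is
odd, $\ell\nmid q$, $K$ is one of $PGSp_n(\Fq)$, $PGO_n^+(\Fq)$, $PGO_n^-(\Fq)$,
and $L$ is a simple $\Lambda PGL_n(\Fq)$-module, then
\[ \dim L^K\leq C_n\quad\text{and}\quad
\dim H^i(K,L)\leq C_n(i+1)^{\varrho-1}\ \text{ for all $i$}, \]
where $\varrho$ is the $\ell$-rank of $K$, the largest rank of an elementary
abelian $\ell$-subgroup.

\section{Notation and Statement of Results}
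We fix a split connected reductive group scheme $\mathbf{G}$ over $\Z$, a closed
embedding $\mathbf{G}\subset SL_m$, and an integer $d\geq1$. The following data
are allowed to vary:
\begin{itemize}
\item a prime $p$; we write $k=\overline{\mathbb{F}}_p$, $G=\mathbf{G}_k$, and
$\cB$ for the variety of Borel subgroups of $G$;
\item an endomorphism $F$ of $G$, which is either the Frobenius map of an
$\Fq$-structure (not necessarily split), or a product of Suzuki or Ree
endomorphisms of simple groups, with $F^2$ the Frobenius map of an
$\mathbb{F}_{q^2}$-structure;
\item an $F$-stable closed subgroup $H$ which has finitely many orbits on $\cB$,
and which is the zero set in $G$ of polynomials of degree at most $d$ in the matrix
entries;
\item a prime $\ell\neq p$; we write $\Lambda=\overline{\mathbb{F}}_\ell$;
\item a simple $\Lambda G^F$-module $L$.
\end{itemize}
A number is called \textbf{bounded} if it has an upper bound depending only on
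the fixed data. By B\'ezout's theorem $|H/H^\circ|$ is bounded, and $H^\circ$
satisfies the same hypotheses as $H$, with a bounded value of $d$. If $G$ is
semisimple and $p$ is odd, a single $d$ serves for the fixed-point groups of all
involutions, since each automorphism is the product of an inner and a pinned one.

\begin{theorem}\label{mainthm}
As the above data vary, only finitely many power series
\[ \sum_{i\geq0}\dim H^i(H^F,L)\,t^i \]
occur. There is a bounded constant $C$ such that
$\dim H^i(H^F,L)\leq C(i+1)^{\varrho-1}$ for all $i\geq0$, where $\varrho$ is the
$\ell$-rank of $H^F$. In particular, $\dim L^{H^F}\leq C$.
\end{theorem}

Applying this to the diagonal subgroup of $G\times G$ and the simple module
$L^*\boxtimes L'$, we obtain:
\begin{corollary}
For a given root datum, only finitely many power series
\[ \sum_{i\geq0}\dim\Ext^i_{G^F}(L,L')\,t^i \]
occur, as $p$, $F$, $\ell\neq p$ and the simple modules $L,L'$ vary.
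\end{corollary}
\noindent
In the same way, the spherical subgroup $GL_{n-1}\subset GL_n\times GL_{n-1}$
gives uniform bounds for the modular branching multiplicities, and their
$\Ext$ analogues, of the finite general linear and unitary groups.

\begin{theorem}\label{decompthm}
The reduction modulo $\ell$ of an ordinary irreducible character of $G^F$ has a
bounded number of composition factors, counted with multiplicity.
\end{theorem}

Recall that the sectional $\ell$-rank of a finite group is the largest rank of
an elementary abelian $\ell$-group which is a quotient of a subgroup. The proof
of the next result uses the classification of finite simple groups.
\begin{theorem}\label{sectthm}
For every prime $\ell$ and all $s,i\geq0$ there is a constant $C(\ell,s,i)$ such that
\[ \dim H^i(\Gamma,V)\leq C(\ell,s,i) \]
for every finite group $\Gamma$ of sectional $\ell$-rank at most $s$ and every
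simple $\Lambda\Gamma$-module $V$.
\end{theorem}

\begin{example}
Neither main hypothesis of Theorem \ref{mainthm} can be dropped. If $\ell=p$ and
$H$ is a maximal unipotent subgroup of $SL_2$, then
$\dim H^1(H^F,\Lambda)=\log_pq$. If $F$ is a Frobenius map and $H$ has infinitely
many orbits on $\cB$, then the dimension of the $H^{F^n}$-fixed space in
$\Lambda[\cB^{F^n}]$ is unbounded in $n$. This module has bounded length by
Theorem \ref{decompthm}, so the multiplicities are unbounded for every
$\ell\neq p$.
\end{example}

We now recall what we need about Deligne--Lusztig varieties. After conjugating
$F$ and $H$, we may assume that the standard Borel subgroup $B=TU$ and its
maximal torus $T$ are $F$-stable. Let $N=\dim U$. A \textbf{word} is a sequence
$\bw=(s_1,\dots,s_r)$ of simple reflections, of length $|\bw|=r\leq N$. It need
not be reduced. The number of words is bounded. With $\dot s_i$ denoting the
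Chevalley representatives, put
\begin{align*}
X(\bw)&=\{(B_0,\dots,B_r)\in\cB^{r+1}\mid
(B_{i-1},B_i)\text{ in position }s_i,\ B_r=F(B_0)\},\\
Y(\bw)&=\{(g_0U,\dots,g_rU)\mid g_{i-1}^{-1}g_i\in U\dot s_iU,\
g_rU=F(g_0)U\}.
\end{align*}
Define $\overline{X}(\bw)$ in the same way as $X(\bw)$, but allowing
$B_{i-1}=B_i$, and let $D_i$ be the locus where $B_{i-1}=B_i$. The following
facts are in \cite[9.11, 9.13]{dl} and \cite[Th\'eor\`eme 1.2]{brcompact}.
\begin{enumerate}
\item[(A)] The map $\pi:Y(\bw)\to X(\bw)$ is a $G^F$-equivariant torsor under a
finite subgroup $T_\bw$ of $T$. In particular, $p\nmid|T_\bw|$.
\item[(B)] $\overline{X}(\bw)$ is smooth and projective of pure dimension $r$,
and the $D_i$ are smooth divisors with normal crossings. The stratum of points lying on
$D_i$ exactly for $i\in I$ is $X(\bv)$, where $\bv$ is obtained from $\bw$ by
deleting the letters indexed by $I$.
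\item[(C)] The local monodromy of $\pi$ around $D_i$ is a homomorphism
$\widehat{\Z}^{(p')}(1)\to T_\bw$ which is the same at all points of $D_i$.
If $\overline{Y}(\bw)$ is the normalization of $\overline{X}(\bw)$ in $Y(\bw)$,
the reduced preimage of the stratum $X(\bv)$ in $\overline{Y}(\bw)$ is
$G^F$-equivariantly isomorphic to $Y(\bv)/A$, for a subgroup $A$ of $T_\bv$.
\end{enumerate}
For $\theta:T_\bw\to\Lambda^\times$, let $\cL_\theta$ be the associated
$G^F$-equivariant local system of rank one on $X(\bw)$, and put
\[ K_{\bw,\theta}=\RG_c(X(\bw),\cL_\theta)\in D^b(\Lambda G^F). \]

All modules are finite-dimensional, and \'etale cohomology has coefficients in
$\Lambda$ unless otherwise indicated. We write $b(K)$ for the total dimension of
the cohomology of a complex $K$, and $b(Z,\cF)$ for $b(\RG_c(Z,\cF))$. For a
finite group $\Gamma$, the symbol $\Lotimes_\Gamma$ means the derived
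coinvariants of the tensor product. If $\Gamma$ acts freely on a variety, then
$\RG_c$ of the quotient is obtained by taking derived coinvariants. A
$\Lambda\Gamma$-module $M$ then defines a local system on the quotient, which we
denote by $\cE_M$.

If $q<2\cdot5^N$, then $|G^F|\leq(q+1)^{\dim G}$ is bounded, and Theorem
\ref{decompthm} is trivial. For the remaining $q$, we will prove Theorems
\ref{decompthm} and \ref{mainthm} by way of the following geometric statements.
\begin{theorem}\label{dlthm}
If $q\geq2\cdot5^N$, the $\Lambda G^F$-module
$\bigoplus_jH^j_c(X(\bw),\cL_\theta)$ has bounded length, for all $\bw$ and
$\theta$.
\end{theorem}
\begin{theorem}\label{langthm}
If $q\geq2\cdot5^N$ and $H$ is connected, then $b(H/H^F,\cE_L)$ is bounded.
\end{theorem}

\section{Proof of Theorems \ref{dlthm} and \ref{decompthm}}
We begin with two general estimates. A collection of varieties, over varying
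fields $k$, is a \textbf{bounded family} if its members are reduced geometric
fibres of one morphism between separated schemes of finite type over $\Z$. In
such a family the dimension and the number of irreducible components are bounded.
By a \textbf{tame line} we mean a $\Lambda$-local system of rank one associated
to a torsor under a finite abelian group of order prime to $p$. The proof of the
first estimate follows \cite{katz}.

\begin{lemma}\label{bettilemma}
If $Z$ runs through a bounded family and $\cL$ is a tame line on $Z$, then
$b(Z,\cL)$ has an upper bound depending only on the family.
\end{lemma}
\begin{proof}
We use induction on the dimension. Partition the geometric generic fibres into
smooth affine pieces, spread out, and apply noetherian induction to the base.
This reduces us to the case that $Z$ is smooth of pure dimension $e$, and is cut
out in an affine space of bounded dimension by equations of bounded degree. The case $e=0$ is
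clear. By Poincar\'e duality it suffices to bound the groups $H^i(Z,\cL)$, which
vanish for $i>e$.

Let $u:Z\to\overline{Z}$ be the inclusion into the projective closure, and let
$\cP=Ru_*\cL$. As $u$ is affine, $\cP[e]$ is perverse. For a general hyperplane
$\Pi$, the section $Z\cap\Pi$ is smooth of dimension $e-1$, and generic base
change \cite[Th.\ finitude, 1.9]{sga}, applied to the universal hyperplane
section, gives $H^i(\overline{Z}\cap\Pi,\cP)=H^i(Z\cap\Pi,\cL)$. Artin's
vanishing theorem gives $H^i_c(\overline{Z}\setminus\Pi,\cP)=0$ for $i<e$. Hence
$H^i(Z,\cL)$ embeds in $H^i(Z\cap\Pi,\cL)$ for $i<e$, and these groups are
bounded by induction.

It remains to bound the Euler characteristic. Lift $\cL$ to characteristic zero
by the Teichm\"uller character. A group of order prime to $p$ acting freely on a
variety acts on its virtual cohomology by a multiple of the regular character
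\cite[\S3]{dl}, so $\chi_c(Z,\cL)=\chi_c(Z,\mathbb{Q}_\ell)$. By \cite{katz}, this
is bounded in terms of the number of variables and the number and degrees of the
equations.
\end{proof}

\begin{lemma}\label{descentlemma}
Let $Z'\to Z$ be a torsor under a smooth affine algebraic group $P$, and let
$\cF$ be a local system on $Z$, with pull-back $\cF'$. Then
$b(Z,\cF)\leq c\,b(Z',\cF')$, where $c$ depends only on upper bounds for
$\dim Z'$, $|P/P^\circ|$ and $b(P^\circ,\Lambda)$.
\end{lemma}
\begin{proof}
We may treat the finite and the connected cases separately. If $P$ is finite,
then $\RG_c(Z,\cF)=\Lambda\Lotimes_P\RG_c(Z',\cF')$. Only group homology in
degrees $a\leq2\dim Z'$ contributes, and $\dim H_a(P,M)\leq|P|^a\dim M$.

If $P$ is connected of dimension $n$, the Leray spectral sequence has
$E_2^{a,e}=H^a_c(Z,\cF)\otimes H^e_c(P)$. Its top row $e=2n$ is $H^*_c(Z,\cF)$ and
receives no differentials. Therefore
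\[ \dim H^a_c(Z,\cF)\leq b(Z',\cF')+b(P,\Lambda)\sum_{a'>a}\dim H^{a'}_c(Z,\cF), \]
and we conclude by descending induction on $a$.
\end{proof}

Now consider a triple $(J,\Sigma,\varphi)$, consisting of a connected $F$-stable
subgroup $J$ of $G$, a $J$-variety $\Sigma$, and a map $\varphi:\Sigma\to G$
with $\varphi(j\sigma)=j\varphi(\sigma)F(j)^{-1}$. The group $G^F$ acts freely,
by left multiplication, on
\[ \widetilde{\Sigma}=\{(\sigma,g)\in\Sigma\times G\mid
g^{-1}F(g)=\varphi(\sigma)\}, \]
with quotient $\Sigma$. We need two kinds of triples.
\begin{enumerate}
\item[(i)] $J=\Sigma=H^\circ$, with $j$ acting by $x\mapsto jxF(j)^{-1}$ and
$\varphi$ the inclusion. By Lang's theorem,
$\widetilde{\Sigma}=G^F\times^{J^F}J$.
\item[(ii)] $J=U$ and, for a word $\bv=(t_1,\dots,t_e)$, $\Sigma$ is the variety
of tuples $(x_0U,\dots,x_eU,x)$ with $x\in G$, $x_0U=U$,
$x_{i-1}^{-1}x_i\in U\dot t_iU$ and $x_eU=xU$. The map $\varphi$ is the last
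coordinate, and $u\in U$ acts by $x_iU\mapsto ux_iU$, $x\mapsto uxF(u)^{-1}$.
The map $(\sigma,g)\mapsto(gx_iU)_i$ makes $\widetilde{\Sigma}$ a $U$-torsor over
$Y(\bv)$, so $\RG_c(\widetilde{\Sigma})=\RG_c(Y(\bv))[-2N]$.
\end{enumerate}
In both cases $J$, $\Sigma$ and $\varphi$ are defined by bounded data not
involving $F$. Only the action of $J$ involves $F$.

\begin{proposition}\label{orbitprop}
In cases \textup{(i)} and \textup{(ii)},
$b(\RG_c(\widetilde{\Sigma})\Lotimes_{G^F}K_{\bw,\theta})$ is bounded.
\end{proposition}
\begin{proof}
By the K\"unneth formula, the complex in question is $\RG_c(Z,\cL)$, where $Z$
is the quotient of $\widetilde{\Sigma}\times X(\bw)$ by $G^F$, and $\cL$ is the
tame line obtained by descending $\cL_\theta$. Conjugating the Borel subgroups by
$g^{-1}$ identifies $Z$ with
\[ \{(\sigma,B_0,\dots,B_r)\mid (B_{i-1},B_i)\text{ in position }s_i,\
B_r={}^{\varphi(\sigma)}F(B_0)\}. \]
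The group $J$ acts on this variety, and the projection to $B_0\in\cB$ is
equivariant.

The number of $J$-orbits on $\cB$ is bounded. Indeed, it is finite, and the
variety $\{(j,B')\in J\times\cB\mid j\in B'\}$ is a union of pieces of pure
dimension $\dim J$, one for each orbit. So there are no more orbits than there are
irreducible components of this variety, which lies in a bounded family.

It therefore suffices to bound $b(Z_O,\cL)$, where $Z_O$ is the preimage of the
orbit $O$ of some $B'\in\cB$. Let $Z'$ be the fibre of $Z$ over $B'$. In the equations
of $Z'$ the map $F$ appears only through the \textbf{constant} $F(B')$. Thus
$J\times Z'$ lies in a bounded family, whose parameters include a pair of Borel
subgroups. The pull-back of $\cL$ under the action map $J\times Z'\to Z_O$ is a
tame line, so its cohomology is bounded by Lemma \ref{bettilemma}.

This action map is a torsor under the reduced group $P=J\cap B'$, followed by a
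base change of the universal homeomorphism $J/P\to O$. The group $P$ lies in a
bounded family, so $|P/P^\circ|$ is bounded; and $b(P^\circ,\Lambda)\leq2^{\dim T}$
because $P^\circ$ is connected and solvable. Lemma \ref{descentlemma} finishes
the proof.
\end{proof}

For the rest of this section we assume that $q\geq2\cdot5^N$. The next lemma
adapts the argument of \cite[9.6, 9.7]{dl} to words which need not be reduced.

\begin{lemma}\label{affinelemma}
The varieties $X(\bw)$ and $Y(\bw)$ are affine.
\end{lemma}
\begin{proof}
We may assume $r\geq1$. Let $\cO(\lambda)$ be the line bundle on $\cB$ attached
to a weight $\lambda$, normalized to be ample when $\lambda$ is strictly
dominant. Let $\alpha_i$ be the simple root of $s_i$. On the variety of pairs in
position $s_i$ or $1$, the bundle $\cO(-s_i\lambda)\boxtimes\cO(\lambda)$
corresponds to $\lng\lambda,\alpha_i^\vee\rng$ times the diagonal.

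Put $\lambda_i=5^{r-i}\cdot2\rho$, where $2\rho$ is the sum of the positive
roots, and embed $\overline{X}(\bw)$ in $\cB^r$ by $(B_0,\dots,B_{r-1})$. The
divisor $\sum_i\lng\lambda_i,\alpha_i^\vee\rng D_i$ has positive coefficients, and
its line bundle is the restriction of
\[ \cO(F^*\lambda_r-s_1\lambda_1)\boxtimes\cO(\lambda_1-s_2\lambda_2)\boxtimes
\cdots\boxtimes\cO(\lambda_{r-1}-s_r\lambda_r). \]
For any simple root $\beta$ we have $\lng s_i\rho,\beta^\vee\rng\leq4$ and
$\lng F^*(2\rho),\beta^\vee\rng\geq q$, the latter also in the Suzuki and Ree
cases. So all the displayed weights are strictly dominant. Thus $X(\bw)$ is the
complement of an ample divisor, and $Y(\bw)$ is finite over it.
\end{proof}

The stabilizers in $G^F$ of points of $Y(\bw)$ are $p$-groups, so
$\RG_c(Y(\bw))$ is a perfect complex of $\Lambda G^F$-modules. By Poincar\'e
duality, so is $\RG(Y(\bw))$. By Lemma \ref{affinelemma}, their cohomology lies in
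degrees $[r,2r]$ and $[0,r]$ respectively. Since projective $\Lambda G^F$-modules
are injective, they are represented by complexes of projectives concentrated in
these same degrees. For $K\in D^b(\Lambda G^F)$, define
\[ \Phi_\bw(K)=\RG_c(Y(\bw))\Lotimes_{G^F}K,\qquad
h_\bw(K)=b(\Phi_\bw(K)),\qquad h(K)=\sum_\bw h_\bw(K). \]
If $M$ is a \textbf{module}, $\Phi_\bw(M)$ has cohomology only in degrees
$[r,2r]$. We then write $h_\bw(M)=h^0_\bw(M)+h^+_\bw(M)$, where $h^0_\bw$ counts
degree $r$ and $h^+_\bw$ counts the higher degrees.

The regular character of $G^F$ is a rational combination of the virtual
characters of the $\RG_c(Y(\bw))$, with $\bw$ reduced \cite[7.5]{dl}. So $\dim M$
is a linear combination of the Euler characteristics of the $\Phi_\bw(M)$, and
\begin{equation}\label{faithfuleqn}
h(M)\geq1\quad\text{for every nonzero module $M$.}
\end{equation}

\begin{lemma}\label{boundarylemma}
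There is a bounded constant $c$ such that, for every module $M$ and word $\bw$,
\[ h^+_\bw(M)\leq c\sum_{|\bv|<|\bw|}h_\bv(M). \]
\end{lemma}
\begin{proof}
Let $u:Y(\bw)\to\overline{Y}(\bw)$ be the inclusion, with complement $\partial$.
There is a distinguished triangle
\[ \RG_c(Y(\bw))\to\RG(Y(\bw))\to Q\to,\qquad Q=\RG(\partial,Ru_*\Lambda). \]
The complex $\RG(Y(\bw))\Lotimes_{G^F}M$ has no cohomology in degrees above $r$.
Hence
\begin{equation}\label{qeqn}
h^+_\bw(M)\leq\sum_{n=r}^{2r-1}\dim H^n(Q\Lotimes_{G^F}M).
\end{equation}

Consider the stratum $Y(\bv)/A$ of $\partial$ indexed by a nonempty set $I$, as
in (B) and (C). The cover is tame, so by Abhyankar's lemma the stalk of
$R^eu_*\Lambda$ at a point of this stratum is
\[ H^e(\Omega,\Lambda)={\textstyle\bigwedge^e}\Hom(\Omega,\Lambda),\qquad
\Omega=\ker\bigl(\widehat{\Z}^{(p')}(1)^I\to T_\bw\bigr). \]
By (C), $\Omega$ is the same at all points of the stratum. The identification is
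canonical, since the factors are indexed by the $G^F$-stable divisors $D_i$.
So on this stratum $R^eu_*\Lambda$ is a constant sheaf with trivial
$G^F$-action, of rank $\binom{|I|}{e}$. It follows that $Q$ is an iterated
extension of a bounded number of complexes $\RG_c(Y(\bv)/A)[-e]$, with $|\bv|<r$
and $0\leq e\leq r$.

As $A$ acts freely on $Y(\bv)$, we have
\[ \RG_c(Y(\bv)/A)\Lotimes_{G^F}M=\Lambda\Lotimes_A\Phi_\bv(M). \]
In \eqref{qeqn} we need the cohomology of this complex only in degrees
$n-e\geq0$. That involves only the groups $H_a(A,H^j\Phi_\bv(M))$ with
$a\leq2N$. Now the Sylow $\ell$-subgroup $A_\ell$ of $A$ is a product of at most
$\dim T$ cyclic groups, and every $\Lambda A_\ell$-module has a filtration with
trivial quotients. So for any $\Lambda A$-module $M'$,
\begin{equation}\label{abelianeqn}
\dim H_a(A,M')\leq\dim H_a(A_\ell,\Lambda)\cdot\dim M'\leq(a+1)^{\dim T}\dim M'.
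\end{equation}
This does not depend on the order of $A$, and the lemma follows.
\end{proof}

\begin{proposition}\label{lengthprop}
There is a bounded constant $c'$ such that, for every $K\in D^b(\Lambda G^F)$, the
length of $\bigoplus_jH^j(K)$ is at most $c'h(K)$.
\end{proposition}
\begin{proof}
Let $M^j=H^j(K)$, and let $M$ be the direct sum of the composition factors of all
the $M^j$, with multiplicities. Fix a word $\bw$ of length $r$. The long exact
sequences give $\sum_jh^+_\bw(M^j)\leq h^+_\bw(M)$. The Euler characteristic of
$\Phi_\bw(M)$ is the sum of those of the $\Phi_\bw(M^j)$, so
\[ h^0_\bw(M)\leq\sum_jh^0_\bw(M^j)+2h^+_\bw(M). \]
Next consider the spectral sequence
$E_2^{a,j}=H^a\Phi_\bw(M^j)\Rightarrow H^{a+j}\Phi_\bw(K)$. The column $a=r$
receives no differentials, and its differentials land in columns $a>r$. So
\[ \sum_jh^0_\bw(M^j)\leq h_\bw(K)+h^+_\bw(M). \]
Combining these inequalities with Lemma \ref{boundarylemma}, we get
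\[ h_\bw(M)\leq h_\bw(K)+4h^+_\bw(M)\leq h_\bw(K)+4c\sum_{|\bv|<r}h_\bv(M). \]
By induction on $r\leq N$, this gives $h(M)\leq c'h(K)$ with $c'$ bounded. As $M$
is semisimple, its length is at most $h(M)$ by \eqref{faithfuleqn}.
\end{proof}

Case (ii) of Proposition \ref{orbitprop} says that $h(K_{\bw,\theta})$ is
bounded. So Theorem \ref{dlthm} follows from Proposition \ref{lengthprop}.

To deduce Theorem \ref{decompthm}, let $\chi$ be an ordinary irreducible
character of $G^F$. By \cite[7.7]{dl}, it occurs in
$H^j_c(X(\bw),\cL_{\tilde\theta})\otimes\overline{\mathbb{Q}}_\ell$ for some
$j$, some reduced word $\bw$, and some character $\tilde\theta$ of $T_\bw$ with
values in the ring of integers of a finite extension of $\mathbb{Q}_\ell$.
Let $\theta$ be the reduction of $\tilde\theta$. By the universal coefficient
sequence, the reduction of $H^j_c(X(\bw),\cL_{\tilde\theta})/\text{torsion}$ is a
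subquotient of $H^j_c(X(\bw),\cL_\theta)$. This has bounded length, so Theorem
\ref{decompthm} is proved.

\section{Proof of Theorems \ref{langthm} and \ref{mainthm}}
We continue to assume $q\geq2\cdot5^N$ until Theorem \ref{langthm} is proved. We
need a variant of the observation of \cite{brderived} that a simple module first
appears in the middle degree.

\begin{lemma}\label{embedlemma}
Every simple module $L$ embeds in $H^r_c(X(\bw),\cL_\theta)$, for some word $\bw$
of length $r$ and some $\theta$.
\end{lemma}
\begin{proof}
By \eqref{faithfuleqn} we can choose $\bw$ of minimal length $r$ with
$\Phi_\bw(L^*)\neq0$. Lemma \ref{boundarylemma} shows that $h^+_\bw(L^*)=0$, so
$H^r\Phi_\bw(L^*)\neq0$. For projective $P$, the norm map identifies
$P\otimes_{G^F}L^*$ with $\Hom_{G^F}(L,P)$. Since $\RG_c(Y(\bw))$ is a complex of
projectives starting in degree $r$, we obtain
\[ 0\neq H^r\Phi_\bw(L^*)=\Hom_{G^F}(L,H^r_c(X(\bw),\pi_*\Lambda)). \]
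A composition series of $\Lambda T_\bw$ gives an equivariant filtration of
$\pi_*\Lambda$ whose quotients have the form $\cL_\theta$. The functor
$H^r_c(X(\bw),-)$ is left exact on local systems, because $X(\bw)$ is smooth and
affine of dimension $r$. So $L$ embeds in $H^r_c(X(\bw),\cL_\theta)$ for one of
these $\theta$.
\end{proof}

Suppose that $H$ is connected, take $\widetilde{\Sigma}$ as in case (i), and put
$\Theta(K)=\RG_c(\widetilde{\Sigma})\Lotimes_{G^F}K$. For a module $M$ we have
$\Theta(M)\cong\RG_c(H/H^F,\cE_M)$, whose cohomology lies in degrees
$[0,2\dim H]$. Let $\beta_i$ be the maximum of $\dim H^i\Theta(L)$ over all simple
$L$, so that $\beta_i=0$ for $i<0$.

Given $L$, choose $\bw$ and $\theta$ as in Lemma \ref{embedlemma}. The complex
$K=K_{\bw,\theta}[r]$ has no cohomology in negative degrees, and the embedding
of $L$ in $H^0(K)$ gives a distinguished triangle
\[ L\to K\to K'\to \]
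in which $K'$ also has no cohomology in negative degrees. By Theorem \ref{dlthm},
the length of $\bigoplus_jH^j(K')$ is at most a bounded number $c_1$. Thus $K'$ is
an iterated extension of at most $c_1$ complexes $L'[-j]$, with $L'$ simple and
$j\geq0$. By Proposition \ref{orbitprop}, $b(\Theta(K))$ is at most a bounded
number $c_2$. The exact sequence
$H^{i-1}\Theta(K')\to H^i\Theta(L)\to H^i\Theta(K)$ now shows that
\[ \beta_i\leq c_2+c_1\max_{j<i}\beta_j. \]
Induction on $i\leq2\dim H$ proves Theorem \ref{langthm}.

We return to arbitrary $q$ and $H$, and put $Z=GL_m(k)/H^F$.
\begin{proposition}\label{glprop}
The total dimension of $H^*(Z,\cE_L)$ is bounded.
\end{proposition}
\begin{proof}
By Poincar\'e duality, and since $L^*$ is also simple, it is enough to bound
$b(Z,\cE_L)$. If $q<2\cdot5^N$, then $|H^F|$ and $\dim L$ are bounded, and we
apply Lemma \ref{descentlemma} to $GL_m\to Z$. Otherwise put $J=H^\circ$, and
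consider the maps
\[ GL_m\times J/J^F\longrightarrow GL_m/J^F\longrightarrow Z, \]
the first given by multiplication. The first is a $J$-torsor, and
$b(J,\Lambda)$ is bounded by Lemma \ref{bettilemma}. The second is a torsor under
$H^F/J^F$, which has bounded order. The pull-back of $\cE_L$ to the left-hand
variety is $\Lambda\boxtimes\cE_L$, with total Betti number
$2^m\,b(J/J^F,\cE_L)$. So the result follows from Theorem \ref{langthm} and two
applications of Lemma \ref{descentlemma}.
\end{proof}

To finish, we use the device by which Venkov proved finite generation of group
cohomology (see \cite{quillen}). The $GL_m$-equivariant cohomology of
$(Z,\cE_L)$ is $H^*(H^F,L)$. So there is a spectral sequence
\begin{equation}\label{boreleqn}
E_2=R\otimes H^*(Z,\cE_L)\Longrightarrow H^*(H^F,L)
\end{equation}
of graded modules over $R=H^*(BGL_m,\Lambda)$, a polynomial ring on generators of
degrees $2,4,\dots,2m$. It has at most $2m^2+1$ nonzero rows, so it degenerates
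after a bounded number of pages.

Say that a graded $R$-module has \textbf{bounded presentation} if it has a
presentation with a bounded number of generators and relations, lying in bounded
nonnegative degrees. Such modules, and three-term complexes of them with
differentials of degree one, are the specializations of finitely many universal
ones, defined over finitely generated $\Z$-algebras. By generic freeness and
noetherian induction, we can stratify the parameter schemes so that the universal
modules, together with the relevant kernels, images and cokernels, are free over
each stratum. This has two consequences, both uniform in $\ell$:
\begin{itemize}
\item modules of bounded presentation have only finitely many Hilbert series;
\item the homology of such a three-term complex again has bounded presentation.
\end{itemize}
By Proposition \ref{glprop}, the page $E_2$ of \eqref{boreleqn}, graded by total
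degree, has bounded presentation. Hence so does each later page, and so does
$E_\infty$. Its Hilbert series is $\sum_i\dim H^i(H^F,L)t^i$, which proves the
first assertion of Theorem \ref{mainthm}.

Finally, $H^*(H^F,L)$ is finitely generated over $H^*(H^F,\Lambda)$, whose Krull
dimension is $\varrho$ by Quillen's theorem \cite{quillen}. So each individual
series has coefficients $O((i+1)^{\varrho-1})$. Only finitely many series occur,
so the implied constant can be chosen uniformly. This completes the proof of
Theorem \ref{mainthm}.

\section{Proof of Theorem \ref{sectthm}}
In this section `bounded' means bounded in terms of $\ell$, $s$ and the
cohomological degree. A reduction to simple groups was given in \cite{gtsect};
we include a proof of the form we need. We use one further fact, which follows
from Symonds' theorem \cite{symonds} that finite $\ell$-groups of sectional rank
at most $s$ have only finitely many graded mod $\ell$ cohomology rings: if $\Gamma$ has
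sectional $\ell$-rank at most $s$, then $\dim H^b(\Gamma,\Fl)$ is bounded. Note
that the hypothesis on $\Gamma$ passes to subgroups and quotients.

First let $\Gamma=S$ be nonabelian simple. The degree of an alternating group, and
the rank of a group of Lie type, are bounded, since large symmetric groups have
large $\ell$-rank. For groups of Lie type in characteristic $\ell$, the size of
the field is bounded too, as one sees from a root subgroup. By the
classification, apart from finitely many groups, $S$ is therefore a normal subgroup of
bounded index in some $G^F$, where $G$ is adjoint simple of bounded rank and of
characteristic $p\neq\ell$. Then $\Ind_S^{G^F}V$ has bounded length, and
\[ H^i(S,V)=H^i(G^F,\Ind_S^{G^F}V) \]
has bounded dimension by Theorem \ref{mainthm} with $H=G$. We also note that in
all cases $\mathrm{Out}(S)$ has a cyclic subgroup of bounded index, namely the
group of field automorphisms in the infinite families.

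Next suppose that $V$ is faithful, so that $O_\ell(\Gamma)=1$. If
$O_{\ell'}(\Gamma)\neq1$, this subgroup has no nonzero fixed vectors and the cohomology
vanishes. Otherwise the generalized Fitting subgroup is a product
$E=S_1\times\cdots\times S_t$ of nonabelian simple groups of order divisible by
$\ell$, with $t\leq s$, and $\Gamma$ embeds in $\mathrm{Aut}(E)$. So $\Gamma$ has a
normal subgroup $\Gamma_1$ of bounded index with
\[ E\leq\Gamma_1\leq\widetilde{S}_1\times\cdots\times\widetilde{S}_t, \]
where each $\widetilde{S}_j/S_j$ is cyclic. The restriction of $V$ to $\Gamma_1$
has bounded length. By the Hochschild--Serre spectral sequence, it is enough to
bound $H^i(\Gamma_1,V')$ for simple $V'$.

Let $V_0$ be a simple $E$-submodule of $V'$, and $I$ its stabilizer in
$\Gamma_1$. The module $V_0$ is an external tensor product, and each factor
extends to its stabilizer in $\widetilde{S}_j$, because the quotient is cyclic.
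Hence $V_0$ extends to $I$. Since $I/E$ is abelian, Clifford theory shows that $V'$ is
induced from an extension of $V_0$ to $I$. Thus $H^*(\Gamma_1,V')$ is the
abutment of a spectral sequence with terms $H^a(I/E,H^b(E,V_0))$. The dimension
of $H^b(E,V_0)$ is bounded by the K\"unneth formula and the simple case. The
abelian group $I/E$ is generated by at most $s$ elements, so the argument of
\eqref{abelianeqn} bounds all these terms.

For the general case we use induction on $i$. Let $\Gamma_0$ be the kernel of the
action on $V$, and consider the spectral sequence
\[ H^a(\Gamma/\Gamma_0,\,H^b(\Gamma_0,\Fl)\otimes V)\Longrightarrow
H^{a+b}(\Gamma,V). \]
Among the terms with $a+b=i$, the one with $b=0$ is bounded by the faithful case.
For $b>0$, the group $H^b(\Gamma_0,\Fl)$ is finite of bounded order, so a normal
subgroup of bounded index in $\Gamma/\Gamma_0$ acts trivially on it. Restricting
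to that subgroup shows that $H^b(\Gamma_0,\Fl)\otimes V$ has bounded length. Since
$a<i$, the corresponding term is bounded by the induction hypothesis. This proves
Theorem \ref{sectthm}.

\end{document}
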